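\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Hq}{\mathbf H}

\title[Positivity of characteristic classes]{Positivity of multiplicative characteristic classes on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chern number $c_2^n$ is positive on every compact irreducible hyperk\"ahler manifold of dimension $2n$, and that so are the Fujiki constants of all powers of $c_2$.

This follows from a pointwise inequality for an infinite-dimensional family of multiplicative characteristic classes. The family contains the Todd class and its square root, and it yields a basis of characteristic numbers that are positive on all hyperk\"ahler manifolds.

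We also classify the convergent multiplicative classes that are pointwise positive on hyperholomorphic bundles. They are given by the Fourier transforms of P\'olya frequency functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a simply-connected compact K\"ahler manifold whose holomorphic two-forms are the multiples of one symplectic form (\emph{hyperk\"ahler manifold} for short). We denote its complex dimension by $2n$. The two known series of examples are the Hilbert schemes of points on K3 surfaces and the generalised Kummer varieties (\cite{beauville}).

The Chern roots of $X$ come in pairs $\pm x_1,\dots,\pm x_n$. The value on $\mathcal T_X$ of the multiplicative class $\phi$ with power series $f$ therefore depends only on
\[
  G(x) := \frac{x}{f(x)f(-x)}.
\]
This series also governs the Hilbert schemes of points on non-compact simply-connected surfaces. For these, Nieper-Wi\ss kirchen \cite{nieper:noncompact} expressed $\phi$ in closed form through the compositional inverse of $G$.

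The Chern numbers of the two series were computed in low dimensions in \cite{egl} and \cite{nieper:kummer}, and all of them came out positive. This led Nieper-Wi\ss kirchen to ask whether all monomial Chern numbers of all hyperk\"ahler manifolds are positive. The question is taken up in \cite{osv} and \cite{li}. Oberdieck, Song and Voisin ask more generally which constraints the cobordism class of a hyperk\"ahler manifold has to satisfy.

Both questions extend to classes of lower degree. Each characteristic class $\alpha\in H^{4k}(X,\R)$ has a \emph{Fujiki constant} $C(\alpha)$ with
\[
  \int_X \alpha\,\beta^{2n-2k} = C(\alpha)\,q(\beta)^{n-k}
  \qquad\text{for all } \beta\in H^2(X,\R)
\]
(\cite{fujiki}, \cite[Theorem~2.1]{beckmann-song}). Here $q$ is the Beauville--Bogomolov form, which is positive on K\"ahler classes. For $k=n$, the constant $C(\alpha)$ is a characteristic number.

The following positivity results are known in all dimensions. The Fujiki constants of $\td^{1/2}$ are positive (\cite{hitchin-sawon}, \cite{nieper:hrr}), and so are those of $\td$ (\cite{jiang}). The proofs use Rozansky--Witten theory. Among the monomials, $C(c_2)$ and $C(c_2^2)$ are positive, and $C(c_4)$ is positive apart from a few possible exceptions (\cite{beckmann-song}). Closest to the present paper is a result of Fu, Wang, Wang and Zheng \cite[Proposition~2.3]{fwwz}. Building on \cite{diverio}, they show that the Segre forms of a hyperk\"ahler metric satisfy $(-1)^kS_{2k}\wedge\omega^{2n-2k}\ge0$. To our knowledge, no monomial Chern number was known to be positive in arbitrary dimension.

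In this paper, we prove that $\phi$ is pointwise non-negative whenever $G$ is a limit of odd real polynomials with only imaginary zeros, and we give a criterion for strict positivity. The Todd class, its square root and the Segre class are three members of this family, and $\exp c_2$ is another one. This answers the question of Nieper-Wi\ss kirchen for the monomial $c_2^n$ on every hyperk\"ahler manifold. It also confines the cobordism classes of these manifolds to an explicit strictly convex cone.

The same inequalities hold for hyperholomorphic bundles, and for these we prove the converse. This classification can be compared with the description of the positive polynomials for ample bundles in \cite{fulton-lazarsfeld}.

Let us say what is not achieved. We do not decide the sign of the other monomial Chern numbers, not even for the two known series. Remark~\ref{rem:limits} shows that positivity of the Chern classes fails for general hyperholomorphic bundles, so that further input will be needed.

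\section{The results}

We fix a multiplicative class $\phi$ with complex coefficients and denote its power series by $f\in1+x\C[[x]]$. We write $\phi_m$ for the component of cohomological degree $2m$.

By Yau's theorem, each K\"ahler class of $X$ contains the K\"ahler form $\omega$ of a hyperk\"ahler metric. We represent characteristic classes of $\mathcal T_X$ by their Chern--Weil forms for this metric. A form of top degree is called non-negative if it is everywhere a non-negative real multiple of $\vol:=\omega^{2n}/(2n)!$.

Our first theorem concerns the tangent bundle.

\begin{theorem}\label{thm:tangent}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$, and let $1\le k\le n$. Assume that
\[
  G(x) = x\,e^{\gamma x^2}\prod_{j\ge1}(1+a_j^2x^2)
  \qquad\text{with}\quad \gamma\ge0,\quad a_j\ge0,\quad \sum_j a_j^2<\infty.
\]
Then the form $\phi_{2k}(\mathcal T_X)\wedge\omega^{2n-2k}$ is non-negative.

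If $\gamma>0$, or if at least $k$ of the $a_j$ are non-zero, then $C(\phi_{2k}(\mathcal T_X))>0$.
\end{theorem}

The proof is given in Section~\ref{sec:proof}.

For $\td^{1/2}$, we have $G(x)=2\sinh(x/2)=x\prod_j(1+x^2/4\pi^2j^2)$. For $\td$, each factor of this product occurs twice. The theorem thus shows that the positivity found in \cite{hitchin-sawon}, \cite{nieper:hrr} and \cite{jiang} already holds for the forms. The choice $G(x)=x(1+x^2)$ gives back the inequality of \cite{fwwz}.

We now turn to Chern numbers. Put $u_i:=-x_i^2$, so that $c_{2k}$ is the $k$-th elementary symmetric function of $u_1,\dots,u_n$. For a partition $\mu$ with conjugate $\mu'$, let
\[
  s_\mu(X) := s_\mu(u_1,\dots,u_n) = \det\bigl(c_{2(\mu'_i-i+j)}\bigr)
\]
be the Schur function in these variables.

\begin{corollary}\label{cor:chern}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$, and let $1\le k\le n$.
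\begin{enumerate}
\item We have $C(c_2^k)>0$. In particular, $\int_X c_2^n>0$.
\item The symmetric polynomial
\[
  Q_k(y_1,\dots,y_k) := \sum_{|\mu|=k} C(s_\mu(X))\,s_\mu(y_1,\dots,y_k)
\]
is positive whenever all $y_j$ are positive.
\item There is a basis of the space of polynomials of cohomological degree $4n$ in $c_2,c_4,\dots,c_{2n}$ whose members have positive integrals over all hyperk\"ahler manifolds of dimension $2n$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $G(x)=xe^{x^2}$, we have $\phi(\mathcal T_X)=\exp\sum_iu_i=\exp c_2$. This gives (1).

For $G(x)=x\prod_{j\le k}(1+y_jx^2)$, Cauchy's identity gives
\begin{equation}\label{eq:cauchy}
  \phi(\mathcal T_X)=\prod_{i,j}\frac1{1-y_ju_i}=\sum_\mu s_\mu(X)\,s_\mu(y_1,\dots,y_k).
\end{equation}
Hence $Q_k(y)=C(\phi_{2k}(\mathcal T_X))$, and (2) follows.

The polynomials $s_\mu(y_1,\dots,y_n)$ with $|\mu|=n$ are linearly independent. We can therefore choose as many positive points $y$ as there are partitions of $n$ such that the matrix $(s_\mu(y))_{\mu,y}$ is invertible. The corresponding classes $\sum_{|\mu|=n}s_\mu(y)s_\mu(X)$ form a basis as in (3).
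\end{proof}

Our second theorem concerns vector bundles. Let $H_r$ be the real vector space of Hermitian $r\times r$ matrices. Let $\Lambda_n$ be the space of real two-forms on $\Hq^n$ that are of type $(1,1)$ for each of the complex structures $I$, $J$, $K$. Consider a bundle of rank $r$ on $X$ with a unitary connection of curvature $\Theta$. It is called \emph{hyperholomorphic} if $\Omega:=\frac i{2\pi}\Theta$ lies in $H_r\otimes\Lambda_n$ at each point (\cite{verbitsky}). The Chern--Weil form of $\phi$ is $\det f(\Omega)$.

We call $\phi$ \emph{positive} if the top degree component of
\[
  \det f(\Omega)\wedge e^{i\lambda}
\]
is non-negative for all $n,r\ge1$, all $\Omega\in H_r\otimes\Lambda_n$ and all $\lambda\in\Lambda_n$. The form $\lambda$ plays the role of the curvature of an auxiliary hyperholomorphic line bundle.

\begin{theorem}\label{thm:bundles}
Assume that $f$ has a positive radius of convergence. Then $\phi$ is positive if and only if
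\begin{equation}\label{eq:polya}
  f(x)=e^{i\beta x-\gamma x^2}\prod_{j\ge1}\frac{e^{-ia_jx}}{1-ia_jx}
  \qquad\text{with}\quad \beta,a_j\in\R,\quad \gamma\ge0,\quad \sum_ja_j^2<\infty.
\end{equation}
In this case, $\phi_{2k}(\mathcal E)\wedge\omega^{2n-2k}$ is non-negative for every hyperholomorphic bundle $\mathcal E$ and every $k\le n$.
\end{theorem}

Apart from the point masses $e^{i\beta x}$, the functions \eqref{eq:polya} are the Fourier transforms of Schoenberg's P\'olya frequency functions.

Taking $f(x)=e^{-x^2}$ and the bundle $\mathcal{E}nd\,\mathcal E$ gives $\int_X\Delta(\mathcal E)^k\omega^{2n-2k}\ge0$ for the discriminant $\Delta=2rc_2-(r-1)c_1^2$ of a hyperholomorphic bundle. For $k=1$, this is Bogomolov's inequality.

\begin{remark}\label{rem:limits}
The functions \eqref{eq:polya} have no zeros, so no rescaling $f(x)=1+tx$, $t\ne0$, of the total Chern class is positive. There is also an explicit example. Let $\theta$ and $\theta'$ be non-zero anti-self-dual forms on the two factors of $\Hq^2$. The diagonal curvature with the four entries $\pm(\theta+\theta')$, $\pm(\theta-\theta')$ has
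\[
  c_4=(\theta^2-\theta'^2)^2=-2\theta^2\theta'^2<0.
\]
A proof that the Euler number of a hyperk\"ahler manifold is positive would thus have to use more about $\mathcal T_X$ than that it is hyperholomorphic.
\end{remark}

\section{The proof}\label{sec:proof}

The idea is to write a characteristic form as the mean of $\exp(i\eta)$ over a random form $\eta\in\Lambda_n$. By Lemma~\ref{lem:pfaffian} below, each $\exp(i\eta)$ contributes with the same sign. The random matrices we need are those of \cite{olshanski-vershik}.

We endow $H_r$ with the scalar product $\tr(\xi A)$. Let $\Phi=\sum_m\Phi_m$ be a formal power series on $H_r$, with $\Phi_m$ homogeneous of degree $m$. We define a linear form on the polynomial functions of $\xi\in H_r$ by
\[
  E_\Phi(P):=\bigl(P(-i\partial)\Phi\bigr)(0).
\]
It is characterised by
\begin{equation}\label{eq:moments}
  E_\Phi\left(\frac{(i\tr\xi A)^m}{m!}\right)=\Phi_m(A)
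  \qquad\text{for all } m\ge0 \text{ and } A\in H_r.
\end{equation}
If $\Phi$ is the Taylor series of the characteristic function of a probability measure having all moments, then $E_\Phi$ is the expectation for this measure. By the Leibniz rule, $E_{\Phi\Psi}(P)$ is obtained from $P(\xi+\xi')$ by applying $E_\Phi$ in $\xi$ and $E_\Psi$ in $\xi'$. For $\Phi(A)=\det f(A)$, we write $E_f$ instead of $E_\Phi$.

Let $\Omega\in H_r\otimes\Lambda_n$ and $\lambda\in\Lambda_n$. For $\xi\in H_r$, the form
\[
  \eta_\xi:=\lambda+\tr(\xi\Omega)
\]
lies in $\Lambda_n$. Lemma~\ref{lem:pfaffian} attaches real numbers $w_1,\dots,w_n$ to it. We put
\[
  P_k(\xi):=e_k(w_1^2,\dots,w_n^2),
\]
where $e_k$ is the elementary symmetric function. By the same lemma, $P_k$ is a polynomial in $\xi$. It takes only non-negative values, and it is homogeneous of degree $2k$ if $\lambda=0$.

Equation \eqref{eq:moments} is a polynomial identity in the entries of $A$. As two-forms commute, we may substitute $\Omega$ for $A$. This gives $\Phi(\Omega)\wedge e^{i\lambda}=E_\Phi(e^{i\eta_\xi})$. With Lemma~\ref{lem:pfaffian}, we arrive at
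\begin{equation}\label{eq:main}
  \bigl(\Phi(\Omega)\wedge e^{i\lambda}\bigr)_{2k}\wedge\frac{\omega^{2n-2k}}{(2n-2k)!}
  =E_\Phi(P_k)\,\vol,
\end{equation}
where the index $2k$ denotes the component of degree $4k$. Both theorems will be deduced from this formula.

\medskip
\emph{The series \eqref{eq:polya} are positive.}
We claim that for these series, $E_f(P)\ge0$ holds for every polynomial $P$ with non-negative values. There are three basic cases.
\begin{itemize}
\item For $f=e^{i\beta x}$, the form $E_f$ is evaluation at the scalar matrix $\beta$.
\item For $f=e^{-\gamma x^2}$ with $\gamma>0$, we have $\det f(A)=e^{-\gamma\tr A^2}$. So $E_f$ is the expectation for a non-degenerate Gaussian measure on $H_r$.
\item For $f=(1-iax)^{-1}$, it is the expectation for the random matrix $\xi=avv^*$, where $v$ is a standard complex Gaussian vector. Indeed, the mean of $\exp(iav^*Av)$ is $\det(1-iaA)^{-1}$, as one sees by diagonalising $A$.
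\end{itemize}
A finite product of such series corresponds to a sum of independent random matrices, so the claim holds for it. The series \eqref{eq:polya} is a coefficientwise limit of such products, and $E_f(P)$ is a polynomial in finitely many coefficients of $f$. This proves the claim.

By \eqref{eq:main}, the ``if'' part and the last assertion of Theorem~\ref{thm:bundles} follow.

\medskip
\emph{The tangent bundle.}
A hyperk\"ahler metric is K\"ahler for each of $I$, $J$, $K$. Its curvature is thus of type $(1,1)$ for each of them, which means that $\mathcal T_X$ is hyperholomorphic. The curvature takes values in the symplectic Lie algebra, so $\tr\Omega^m=0$ for odd $m$. Hence even the form $\det f(\Omega)$ depends only on $G$. Under the hypothesis of Theorem~\ref{thm:tangent}, we may therefore assume that
\[
  f(x)=e^{-\gamma x^2/2}\prod_j\frac{e^{-ia_jx}}{1-ia_jx}.
\]
This is of the shape \eqref{eq:polya}, and the first assertion of the theorem follows.

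For the second assertion, suppose that $C(\phi_{2k}(\mathcal T_X))=0$. We use \eqref{eq:main} with $r=2n$ and $\lambda=0$. A continuous non-negative form with integral zero vanishes, so $E_f(P_k)=0$ at every point of $X$.

We split off a factor of $f$. If $\gamma>0$, let $f_1:=e^{-\gamma x^2/2}$. Otherwise we may assume that $a_1,\dots,a_k>0$, and we let $f_1:=\prod_{j\le k}(1-ia_jx)^{-1}$. In both cases, $f_2:=f/f_1$ is again of the shape \eqref{eq:polya}. The form $E_{f_1}$ is the expectation for a measure whose support $\Sigma$ is a cone. In the first case, $\Sigma=H_{2n}$. In the second case, $\Sigma$ consists of the positive semi-definite matrices of rank at most $k$.

Let $\widetilde P(\xi)$ be the result of applying $E_{f_2}$ in $\xi'$ to $P_k(\xi+\xi')$. This polynomial has non-negative values, and $E_{f_1}(\widetilde P)=E_f(P_k)=0$. Hence it vanishes on $\Sigma$. Its homogeneous component of degree $2k$ is $P_k$, and $\Sigma$ is a cone. We conclude that $P_k$ vanishes on $\Sigma$, at every point of $X$.

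In the first case, $P_k$ vanishes identically. Then for each $\xi$, fewer than $k$ of the $w_j$ are non-zero, and $P_n$ vanishes identically as well. By \eqref{eq:main}, all Chern numbers of $X$ are zero. This contradicts $\int_X\td(\mathcal T_X)=\chi(X,\mathcal O_X)=n+1$. The first case is settled. In particular, we now know that $C(c_2^k)>0$.

In the second case, let $b_1,\dots,b_k\ge0$ be arbitrary. The random matrix $\sum_jb_jv_jv_j^*$ takes values in $\Sigma$. By \eqref{eq:main} and \eqref{eq:cauchy}, we get $Q_k(b_1^2,\dots,b_k^2)=0$. The Schur polynomials of degree $k$ in $k$ variables are linearly independent, so $C(s_\mu(X))=0$ for all partitions $\mu$ of $k$. But $c_2^k$ is a linear combination of these $s_\mu(X)$, and $C(c_2^k)>0$. This contradiction proves Theorem~\ref{thm:tangent}.

\medskip
\emph{Every positive class is of the shape \eqref{eq:polya}.}
We shall use two known theorems.

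The first is due to Nussbaum \cite[Theorem~10]{nussbaum}. Let $E$ be a linear form on $\R[z_1,\dots,z_N]$ with $E(P^2)\ge0$ for all $P$. Assume that $\sum_mE(z_a^{2m})^{-1/2m}=\infty$ for each $a$. Then $E$ is integration against a positive measure on $\R^N$.

The second is due to Pickrell \cite{pickrell} and to Olshanski and Vershik \cite[Theorems~2.1 and~2.9]{olshanski-vershik}. Let $f\colon\R\to\C$ be continuous with $f(0)=1$. Then $A\mapsto\det f(A)$ is a positive definite function on $H_r$ for all $r$ if and only if $f$ is of the shape \eqref{eq:polya}.

Assume now that $\phi$ is positive and $f$ is convergent, and fix $r$. Choose an orthonormal basis $(A_a)$ of $H_r$, with coordinates $z_a=\tr(\xi A_a)$. Let $P$ be a real polynomial in the $z_a$. By Lemma~\ref{lem:determinant}, there are real symmetric matrices $M_0$ and $M_a$, of some size $n$, with
\[
  \det\Bigl(M_0+\sum_az_aM_a\Bigr)=\pm2P.
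\]
Let $M\mapsto\eta^M$ be the linear map from Lemma~\ref{lem:pfaffian}, and put
\[
  \lambda:=\eta^{M_0},\qquad \Omega:=\sum_aA_a\otimes\eta^{M_a}.
\]
Then $\eta_\xi$ is the form attached to $M_0+\sum_az_aM_a$, so $P_n=4P^2$. By \eqref{eq:main} with $k=n$, the positivity of $\phi$ gives
\[
  E_f(P^2)\ge0.
\]
As $4P=(P+1)^2-(P-1)^2$, the form $E_f$ is real on real polynomials.

Since $\det f(A)$ converges near zero, Cauchy's estimates give a constant $B$ with $E_f(z_a^{2m})\le(2m)!\,B^{2m}$ for all $a$ and all $m\ge1$. By Nussbaum's theorem, $E_f$ is integration against a probability measure $\nu_r$ on $H_r$. By the same estimate, $\cosh(\epsilon z_a)$ is integrable for $0<\epsilon<1/B$. The characteristic function $\widehat\nu_r$ is therefore real-analytic on $H_r$, and its Taylor series at zero is $\det f(A)$.

For $r=1$, this shows that $\widehat\nu_1$ continues $f$ holomorphically to a strip around the real axis. We denote the continuation by $f$ again. The function $\det f(A)$ is then real-analytic on all of $H_r$ and agrees with $\widehat\nu_r$ near zero. So the two functions agree everywhere, and $\det f(A)$ is positive definite for every $r$. By the second theorem quoted above, $f$ is of the shape \eqref{eq:polya}.

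This finishes the proof of Theorem~\ref{thm:bundles}, up to the two lemmas of the next section.

\section{Two lemmas from linear algebra}

It remains to supply the two statements about determinants used above. The first one fixes the sign of the powers of a form in $\Lambda_n$. For the curvature forms attached to single tangent vectors, this sign is the basis of \cite[Proposition~2.3]{fwwz}.

We write $g$ for the standard metric on $\Hq^n$ and put $\omega=g(I\cdot,\cdot)$.

\begin{lemma}\label{lem:pfaffian}
For each $\eta\in\Lambda_n$, there are real numbers $w_1,\dots,w_n$ with
\[
  \frac{(i\eta)^{2k}}{(2k)!}\wedge\frac{\omega^{2n-2k}}{(2n-2k)!}=e_k(w_1^2,\dots,w_n^2)\,\vol
  \qquad\text{for } 0\le k\le n.
\]
Moreover, there is a linear map $M\mapsto\eta^M$ from the real symmetric $n\times n$ matrices to $\Lambda_n$ such that the $w_j$ of $\eta^M$ can be taken to be the eigenvalues of $M$.
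\end{lemma}

\begin{proof}
For a real two-form $\eta$, define $S$ by $\eta(u,v)=\omega(Su,v)$. The form $\eta$ is $I$-invariant if and only if $S$ commutes with $I$, and then $S$ is self-adjoint. Since $\omega(Ju,Jv)=-\omega(u,v)$, the form $\eta$ is $J$-invariant if and only if $S$ anticommutes with $J$. Invariance under $K=IJ$ follows from the other two.

Let $\eta\in\Lambda_n$. Then $J$ exchanges the eigenspaces of $S$ for the eigenvalues $w$ and $-w$, and the kernel of $S$ is a quaternionic subspace. The $2n$ eigenvalues of $S$ as a complex endomorphism of $(\Hq^n,I)$ can thus be listed as $\pm w_1,\dots,\pm w_n$. Choose a unitary eigenbasis, and let $\alpha_j$ and $\alpha_j'$ be the area forms of its complex lines. Then
\[
  \omega=\sum_j(\alpha_j+\alpha_j'),\qquad \eta=\sum_jw_j(\alpha_j-\alpha_j').
\]
The top degree component of $\exp(t\omega+i\eta)$ is therefore
\[
  \prod_j(t+iw_j)(t-iw_j)\,\vol=\prod_j(t^2+w_j^2)\,\vol.
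\]
Comparing the coefficients of $t^{2n-2k}$ gives the formula.

For the last assertion, write $\Hq^n=\R^n\otimes_\R\Hq$. Decompose $\Hq$ into a complex line for $I$ and its image under $J$. Let $S_0$ be $1$ on the first summand and $-1$ on the second. Then $M\otimes S_0$ is self-adjoint, commutes with $I$ and anticommutes with $J$. Its eigenvalues are those of $M$ together with their negatives. We let $\eta^M$ be the corresponding form.
\end{proof}

The second lemma says that every polynomial is a symmetric determinant. This is known (\cite{hmv}). We include a short proof.

\begin{lemma}\label{lem:determinant}
For each $P\in\R[z_1,\dots,z_N]$, there is a real symmetric matrix $M(z)$ with affine-linear entries such that $\det M(z)=\pm2P(z)$.
\end{lemma}

\begin{proof}
Consider first a monomial $P=c\,z_{a_1}\cdots z_{a_d}$. Let $U$ be the matrix of size $d+1$ with ones on the diagonal, the entries $-z_{a_1},\dots,-z_{a_d}$ directly above it, and zeros elsewhere. The upper right entry of $U^{-1}$ is $z_{a_1}\cdots z_{a_d}$.

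Taking direct sums over the monomials of a general $P$, we obtain a matrix $U$ with affine-linear entries and constant vectors $u$, $v$ such that
\[
  \det U=1\qquad\text{and}\qquad P=v^TU^{-1}u.
\]
Put
\[
  M:=\begin{pmatrix}0&u^T&v^T\\ u&0&U\\ v&U^T&0\end{pmatrix}.
\]
The block obtained by deleting the first row and column has determinant $\pm1$. Its inverse is $\left(\begin{smallmatrix}0&(U^T)^{-1}\\ U^{-1}&0\end{smallmatrix}\right)$. Taking the Schur complement yields
\[
  \det M=\pm\bigl(u^T(U^T)^{-1}v+v^TU^{-1}u\bigr)=\pm2P.\qedhere
\]
\end{proof}

\begin{thebibliography}{FWWZ}

\bibitem[Be]{beauville}
A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem[BS]{beckmann-song}
T.~Beckmann and J.~Song, \emph{Second Chern class and Fujiki constants of hyperk\"ahler manifolds}, arXiv:2201.07767.

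\bibitem[Di]{diverio}
S.~Diverio, \emph{Segre forms and Kobayashi--L\"ubke inequality}, arXiv:1503.02512.

\bibitem[EGL]{egl}
G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001), 81--100.

\bibitem[FWWZ]{fwwz}
J.~Fu, B.~Wang, S.~Wang and Z.~Zheng, \emph{A sharp bound for the second Betti number of hyperk\"ahler sixfolds}, arXiv:2610.15803.

\bibitem[Fu]{fujiki}
A.~Fujiki, \emph{On the de Rham cohomology group of a compact K\"ahler symplectic manifold}, Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math. \textbf{10} (1987), 105--165.

\bibitem[FL]{fulton-lazarsfeld}
W.~Fulton and R.~Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. \textbf{118} (1983), 35--60.

\bibitem[HMV]{hmv}
J.~W. Helton, S.~McCullough and V.~Vinnikov, \emph{Noncommutative convexity arises from linear matrix inequalities}, J. Funct. Anal. \textbf{240} (2006), 105--191.

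\bibitem[HS]{hitchin-sawon}
N.~Hitchin and J.~Sawon, \emph{Curvature and characteristic numbers of hyper-K\"ahler manifolds}, Duke Math. J. \textbf{106} (2001), 599--615.

\bibitem[Ji]{jiang}
C.~Jiang, \emph{Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds}, J. Algebraic Geom. \textbf{32} (2023), 239--269.

\bibitem[Li]{li}
P.~Li, \emph{The complex genera, symmetric functions and multiple zeta values}, arXiv:2112.01192.

\bibitem[NW1]{nieper:kummer}
M.~A. Nieper-Wi\ss kirchen, \emph{On the Chern numbers of the generalised Kummer varieties}, arXiv:math/0204197.

\bibitem[NW2]{nieper:hrr}
M.~A. Nieper-Wi\ss kirchen, \emph{Hirzebruch--Riemann--Roch formulae on irreducible symplectic K\"ahler manifolds}, J. Algebraic Geom. \textbf{12} (2003), 715--739.

\bibitem[NW3]{nieper:noncompact}
M.~A. Nieper-Wi\ss kirchen, \emph{Characteristic classes of the Hilbert schemes of points on non-compact simply-connected surfaces}, arXiv preprint, 2007.

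\bibitem[Nu]{nussbaum}
A.~E. Nussbaum, \emph{Quasi-analytic vectors}, Ark. Mat. \textbf{6} (1965), 179--191.

\bibitem[OSV]{osv}
G.~Oberdieck, J.~Song and C.~Voisin, \emph{Hilbert schemes of K3 surfaces, generalized Kummer, and cobordism classes of hyper-K\"ahler manifolds}, arXiv:2110.02211.

\bibitem[OV]{olshanski-vershik}
G.~Olshanski and A.~Vershik, \emph{Ergodic unitarily invariant measures on the space of infinite Hermitian matrices}, Amer. Math. Soc. Transl. Ser.~2 \textbf{175} (1996), 137--175.

\bibitem[Pi]{pickrell}
D.~Pickrell, \emph{Mackey analysis of infinite classical motion groups}, Pacific J. Math. \textbf{150} (1991), 139--166.

\bibitem[Ve]{verbitsky}
M.~Verbitsky, \emph{Hyperholomorphic bundles}, arXiv:alg-geom/9307008.

\end{thebibliography}

\end{document}
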